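\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defa}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{nota}[thm]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pg}{\mathbb{P}_g}
\newcommand{\Eg}{\mathbb{E}_g}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\area}{Area}
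\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\arcsinh}{arcsinh}

\title[Tangles and small eigenvalues]{Tangles and the small eigenvalues\\ of random hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the spectrum below $1/4$ of a Weil--Petersson random hyperbolic surface of large genus $g$, outside an event of probability $\exp(-g^c)$. Up to a small error, it is the discrete spectrum of the infinite-area surface obtained by attaching funnels to the tangles. Tangles are therefore the only obstruction to a near-optimal spectral gap, at every order in $1/g$ and well beyond.

We deduce that, for every $k \geq 1$ and $\lambda \in (0,1/4)$, the probability that $\lambda_k \leq \lambda$ is equivalent to $C_k(\lambda)\, g^{-k}$. The constant is an explicit volume in a moduli space of surfaces with funnels, and we identify the limit law of the small eigenvalues on this rare event. The proof shows that a small eigenvalue which does not come from a tangle forces a large deviation in the number of short simple closed geodesics.
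\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A typical hyperbolic surface of large genus has no non-zero Laplace eigenvalue noticeably smaller than $1/4$. This article is about the surfaces which do have such eigenvalues. We determine how rare they are, what they look like, and where their eigenvalues lie.

\subsection{The spectral gap of random hyperbolic surfaces}

Let $\cM_g$ be the moduli space of closed oriented hyperbolic surfaces of genus $g$. We write $\Pg$ and $\Eg$ for the probability and expectation given by the normalized Weil--Petersson volume, and $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$ for the eigenvalues of the Laplacian of $X\in\cM_g$.

Mirzakhani \cite{Mir13} showed that $\lambda_1$ is bounded away from zero with probability tending to one. The lower bound was raised to $3/16-\epsilon$ by Wu--Xue \cite{WX} and Lipnowski--Wright \cite{LW}, and then to the optimal value $1/4-\epsilon$ by Anantharaman--Monk \cite{AM1,AM2}. Hide--Macera--Thomas \cite{HMT} gave a second proof, in which $\epsilon$ is a negative power of $g$. Extensions to surfaces with a growing number of cusps appear in \cite{Hua,HHMTWZ}.

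\subsection{The problem of tangles}

A \emph{tangle} is a small subsurface with a short boundary \cite{MT,LW}. Tangles are unlikely, but they create small eigenvalues. In \cite[\S 9]{AM1}, Anantharaman and Monk use them to prove that, for small $a$ and large $g$,
\begin{equation}\label{e:AM}
c_1\frac{a^2}{g}\leq \Pg(\lambda_1\leq a)\leq c_2\frac{a}{g},
\end{equation}
and conclude that the second-order term of the density of closed geodesics is not a Friedman--Ramanujan function. The trace estimate of \cite{HMT} extends the upper bound $O(1/g)$ to every fixed $a<1/4$.

These results leave three questions open. Are tangles the \emph{only} source of small eigenvalues, or do other mechanisms appear at higher orders in $1/g$? What is the actual probability in \eqref{e:AM}? What is the cost of having $k$ small eigenvalues? For regular graphs, the link between tangles and the order of the failure probability is part of Friedman's theorem \cite{Fri}, and was refined in \cite{CGTV}. For surfaces, we know of no result of this kind past the order $1/g$.

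\subsection{Surfaces with funnels}

Let $Y$ be a compact hyperbolic surface, possibly disconnected, each component of which has non-empty geodesic boundary. We denote by $\chi(Y)$ its \emph{absolute} Euler characteristic, and by $Y^\infty$ the complete surface obtained by attaching a funnel to each boundary curve. The essential spectrum of $Y^\infty$ is $[1/4,\infty)$.

\begin{nota}
We list the eigenvalues of $Y^\infty$ below $1/4$, with multiplicity, as $\mu_1(Y)\leq\mu_2(Y)\leq\cdots$. We set $\mu_j(Y)=1/4$ if there are fewer than $j$ of them, and in particular if $Y$ is empty.
\end{nota}

Let $\cY_k$ be the set of such oriented surfaces with $\chi(Y)=k$, up to isometry. For $\x\in\R_{>0}^n$, let $\cY_k(\x)$ be the moduli space of those with $n$ labelled boundary curves of lengths $\x$. It is a finite union of products of the usual moduli spaces, and so carries a Weil--Petersson volume (see \S\ref{s:mirz} for the normalization). We define a measure on $\cY_k$ by
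\begin{equation}\label{e:mk}
\fm_k(A):=\sum_{n=1}^{3k}\frac1{n!}\int_{\R_{>0}^n}\Vol\{Y\in\cY_k(\x) : Y\in A\}\prod_{i=1}^n2\sinh\Big(\frac{x_i}2\Big)\dd x_i .
\end{equation}

\subsection{Statement of the main results}

Our first theorem says that the small spectrum of $X$ is the spectrum of its tangles. Subsurfaces always have geodesic boundary, and may be disconnected or empty.

\begin{thm}\label{t:structure}
There are absolute constants $c_0,C>0$ with the following property. Let $\eta\in(0,1/50]$, let $g$ be large enough, and let $\log g\leq u\leq g^{c_0\eta}$. With probability at least $1-e^{-u}$, the surface $X\in\cM_g$ contains a subsurface $Y$ such that
\[
\chi(Y)\leq u,\qquad \ell(\partial Y)\leq 6\eta\,\chi(Y)\log g,
\]
and, for all $j\geq1$,
\begin{equation}\label{e:main}
\Big|\min\Big(\lambda_j(X),\frac14\Big)-\mu_j(Y)\Big|\leq \frac{C\log u}{\eta^2\log g}.
\end{equation}
\end{thm}

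For $u=(\log g)^2$, the error is $O(\log\log g/\log g)$ and the exceptional probability is smaller than every power of $1/g$. Taking $u$ to be a small power of $g$ yields the following.

\begin{cor}\label{c:free}
For $\epsilon>0$ and $\eta\in(0,1/50]$, there exists $c>0$ such that the following hold for large $g$.
\begin{enumerate}
\item The probability that $\lambda_1\leq1/4-\epsilon$, while $X$ contains no pair of pants or once-holed torus of boundary length at most $6\eta\log g$, is at most $\exp(-g^c)$.
\item For all $1\leq k\leq g^c$, we have $\Pg(\lambda_k\leq1/4-\epsilon)\leq g^{-(1-9\eta)k}$.
\end{enumerate}
\end{cor}

The case $k=1$ of the second point recovers the optimal spectral gap theorem. For each fixed $k$, we obtain exact asymptotics.

\begin{thm}\label{t:sharp}
For every $k\geq1$ and $\lambda\in(0,1/4)$,
\[
\lim_{g\to\infty}g^k\,\Pg(\lambda_k\leq\lambda)=\frac{\fm_k\{\mu_k\leq\lambda\}}{(8\pi^2)^k}\in(0,\infty).
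\]
Conditionally on $\lambda_k\leq\lambda$, the vector $(\lambda_1,\ldots,\lambda_k)$ converges in distribution to $(\mu_1(Y),\ldots,\mu_k(Y))$, where the law of $Y$ is the normalized restriction of $\fm_k$ to $\{\mu_k\leq\lambda\}$. Under the same conditioning, $\min(\lambda_{k+1},1/4)\to1/4$ in probability.
\end{thm}

\begin{exa}
If $k=1$, then $Y$ is a pair of pants or a once-holed torus. Let $\delta(Y)$ be the critical exponent of its fundamental group. By Patterson's theorem, $\mu_1(Y)=\delta(Y)(1-\delta(Y))$ when $\delta(Y)>1/2$, and $\mu_1(Y)=1/4$ otherwise. Hence, for $1/2<s<1$, the quantity $8\pi^2g\,\Pg(\lambda_1\leq s(1-s))$ converges to
\[
\frac16\int_{\{\x\in\R_{>0}^3\,:\,\delta\geq s\}}\prod_{i=1}^32\sinh\frac{x_i}2\dd x_i+\int_0^\infty\Vol\{Y\in\cM_{1,1}(x):\delta(Y)\geq s\}\,2\sinh\frac x2\dd x .
\]
This is the sharp form of \eqref{e:AM}.
\end{exa}

\begin{rem}
Our results locate eigenvalues up to an error $\log\log g/\log g$. They say nothing about a narrower window around $1/4$, where the theorem of \cite{HMT} is stronger for typical surfaces.
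\end{rem}

\subsection{The method}

In the trace method, an eigenvalue $1/4-\sigma^2$ must outweigh the contribution of the roughly $g$ eigenvalues above $1/4$. This requires geodesics of length at least $\sigma^{-1}\log g$, whose topologies are very complicated. We avoid them in three steps.

In Section \ref{s:rigid}, we show that the contribution of the spectrum above $1/4$ is deterministic up to an error $u^C$, outside an event of probability $e^{-u}$. This uses the polynomial method of Chen--Garza-Vargas--Tropp--van Handel \cite{CGTV}, in the form given to it in \cite{MPvH,HMT}. We apply it to high moments of a trace, and compute no coefficient of any expansion. Kim and Tao \cite{KT} used the polynomial method to prove eigenvalue rigidity for random covers.

Once this contribution is subtracted, a small eigenvalue is visible on geodesics of length $\eta\log g$. In Section \ref{s:short}, we gather the tangles at this scale in a subsurface $Y$. The remaining short geodesics are simple and disjoint, and we prove a Chernoff bound for them, using factorial moments as in \cite{MP}.

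In Section \ref{s:proof}, we impose a Dirichlet condition on $Y$. This removes the geodesics of $Y$ from the heat trace by positivity, and leaves no room for a second small eigenvalue. Theorem \ref{t:sharp} is then proven in Section \ref{s:sharp}.

\section{Preliminaries}

\subsection{Notations}

The letter $C$ stands for an absolute constant which may change from line to line. The threshold implicit in ``$g$ large'' may depend on the fixed parameters ($\eta$, $\epsilon$, $\lambda$, and $k$ in Section \ref{s:sharp}), but never on $u$. We write $|\x|=\sum_ix_i$ and $\log^+=\max(\log,0)$.

\subsection{Hyperbolic geometry}

We refer to \cite{Bus} for the collar lemma and other standard facts. Let $\cG(X)$ be the set of primitive oriented closed geodesics of $X$. For a compact hyperbolic surface, closed or with geodesic boundary,
\begin{equation}\label{e:count}
\#\{\gamma\in\cG(X):\ell(\gamma)\leq R\}\leq C\chi(X)e^R,
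\end{equation}
see \cite[\S2.2]{AM1}.

A \emph{multi-curve} is a finite set of disjoint simple closed geodesics, and its \emph{pieces} are the components of its complement. A \emph{subsurface} $Y\subset X$ is the closure of a union of pieces of some multi-curve. We write $\partial Y$ for its topological boundary, $Y^c$ for the closure of $X\setminus Y$, and $N_r(Y)$ for its open $r$-neighbourhood. Then
\begin{equation}\label{e:area}
\area N_r(Y)\leq2\pi\chi(Y)+\ell(\partial Y)\sinh r .
\end{equation}

The next result is due to Otal--Rosas \cite{OR} in finite area, and to Ballmann--Matthiesen--Mondal \cite{BMM} in general.

\begin{thm}\label{t:BMM}
A complete hyperbolic surface $Z$ of finite type and negative Euler characteristic has at most $\chi(Z)$ eigenvalues below $1/4$.
\end{thm}

In particular, $\mu_j(Y)=1/4$ for $j>\chi(Y)$. The hyperbolic plane, hyperbolic cylinders, and their subdomains with Dirichlet conditions have no spectrum below $1/4$.

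We shall use the IMS localization formula in the following form.

\begin{lem}\label{l:IMS}
Let $K$ be a closed subset of a complete surface $Z$, let $w>0$, and set $\phi=\frac{\pi}{2w}\min(\dist(\cdot,K),w)$. The map $f\mapsto(f\cos\phi,f\sin\phi)$, from $H^1(Z)$ to $H_0^1(N_w(K))\oplus H_0^1(Z\setminus K)$, preserves the $L^2$-norm. It increases the Dirichlet energy by at most $\frac{\pi^2}{4w^2}\|f\|^2$.
\end{lem}

\begin{proof}
We have $|\nabla(f\cos\phi)|^2+|\nabla(f\sin\phi)|^2=|\nabla f|^2+f^2|\nabla\phi|^2$.
\end{proof}

\subsection{The Selberg trace formula}

Write $\lambda=1/4+r^2$. Let $F$ be an even finite linear combination of translated Gaussians, and $h(r)=\int_\R F(\ell)e^{-ir\ell}\dd\ell$. For $X\in\cM_g$,
\begin{equation}\label{e:selberg}
\sum_{j\geq0}h(r_j)=I(h)+\sum_{\gamma\in\cG(X)}G_F(\ell(\gamma)),
\end{equation}
where
\[
I(h)=(g-1)\int_\R h(r)\,r\tanh(\pi r)\dd r,\qquad G_F(\ell)=\sum_{m\geq1}\frac{\ell F(m\ell)}{2\sinh(m\ell/2)}.
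\]
We record that
\begin{equation}\label{e:b}
\sum_{m\geq1}\frac{\ell}{2\sinh(m\ell/2)}\leq\begin{cases}C(1+\log(1/\ell))&\text{if }\ell\leq1,\\ C\ell e^{-\ell/2}&\text{if }\ell\geq1.\end{cases}
\end{equation}
The function $h=e^{-t\lambda}$ corresponds to $F_t(\ell)=(4\pi t)^{-1/2}e^{-t/4-\ell^2/4t}$. In that case we write $I_t$ and $G_t$ for $I(h)$ and $G_F$. The number $I_t$ is $\area(X)$ times the diagonal value of the heat kernel of the hyperbolic plane. There are at most $3g-3$ unoriented primitive geodesics shorter than $1$, so \eqref{e:count} and \eqref{e:b} give
\begin{equation}\label{e:apriori}
\Tr e^{-\Delta}\leq Cg\big(1+\log^+(1/\sys X)\big).
\end{equation}

\subsection{Mirzakhani's integration formula}\label{s:mirz}

Let $V_{h,n}(\x)$ be the Weil--Petersson volume of $\cM_{h,n}(\x)$, with $V_{h,n}=V_{h,n}(0)$ and $V_g=V_{g,0}$. As usual, the volume on $\cM_{1,1}(x)$ includes a factor $1/2$ for the elliptic involution.

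Consider a multi-curve with $m$ components which are ordered and oriented. Its \emph{type} $\tau$ is the partition of its $2m$ sides according to the pieces, together with the genera of the pieces. Let $\cM_\tau(\x)$ be the product of the moduli spaces of the pieces when the curves have lengths $\x$, and let $V_\tau$ be its volume at $\x=0$. For $g\geq3$ and any non-negative or integrable function $\Phi$ of the geometry of the pieces,
\begin{equation}\label{e:mirz}
\Eg\Big[\sum_{\fc\text{ of type }\tau}\Phi(X\setminus\fc)\Big]=\frac1{V_g}\int_{\R_{>0}^m}\Big(\int_{\cM_\tau(\x)}\Phi\dd\!\Vol\Big)\prod_{i=1}^mx_i\dd x_i .
\end{equation}
This is Mirzakhani's formula \cite{Mir07}, with the conventions of \cite[\S2.4 and \S5.2]{AM1}.

\subsection{Estimates on Weil--Petersson volumes}

We need three classical estimates \cite{Mir13,MZ,MP,NWX}. The first is
\begin{equation}\label{e:V1}
V_{h,n}(\x)\leq V_{h,n}\prod_{i=1}^n\frac{\sinh(x_i/2)}{x_i/2}\leq V_{h,n}\,e^{|\x|/2}.
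\end{equation}
For the second, let $v(\chi)=(4\pi^2)^\chi\chi!\,\chi^{-3/2}$. The Mirzakhani--Zograf asymptotics for $n\leq3$ and Mirzakhani's inequality $V_{h-1,n+4}\leq V_{h,n+2}$ give, for all signatures,
\begin{equation}\label{e:V2}
V_{h,n}\leq C\,v(2h-2+n),\qquad V_g\geq C^{-1}v(2g-2).
\end{equation}
Thirdly, if $n$ and $k$ are fixed and $2h-2+n=2g-2-k$, then
\begin{equation}\label{e:V3}
\frac{V_{h,n}(\x)}{V_g}=\frac{1+o(1)}{(8\pi^2g)^k}\prod_{i=1}^n\frac{\sinh(x_i/2)}{x_i/2}
\end{equation}
as $g\to\infty$, uniformly for bounded $\x$.

Our one deep input is the effective version, proven by Hide--Macera--Thomas, of the large-genus expansions of \cite{MZ,AM3}. The following weak form is enough.

\begin{thm}[\cite{HMT}]\label{t:HMT}
There is an absolute constant $C$ such that the following holds. For integers $k\geq2$, $1\leq b\leq k$ and $b/2\leq a\leq k$, there are continuous functions $\alpha_0,\ldots,\alpha_{k-1}$ such that, for $g\geq k^C$ and $\x\in\R_{\geq0}^b$ with $|\x|\leq k$,
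\[
\Big|\frac{V_{g-a,b}(\x)}{V_g}-\sum_{i=0}^{k-1}\frac{\alpha_i(\x)}{g^i}\Big|\leq\frac{k^{Ck}}{g^k}.
\]
\end{thm}

This is the product of the expansion of $V_{h,n}(\x)/V_{h,n}$ in \cite[Theorem 1.6]{HMT} with at most $3k$ of the companion expansions, proven there, of $V_{h-1,n+2}/V_{h,n}$ and $V_{h,n}/V_{h,n+1}$.

Let us now sum over types. The \emph{index} of a type is $2g-2-\chi_1$, where $\chi_1$ is the largest absolute Euler characteristic of a piece.

\begin{lem}\label{l:types}
Let $g$ be larger than an absolute constant, $1\leq m\leq g^{1/20}$ and $0\leq k\leq g^{1/20}$. There are at most $(2m+2)^{4k}$ types with $m$ components and index $k$. Furthermore, with $0^0=1$,
\[
\sum_{\substack{\tau\text{ with $m$ components}\\ \mathrm{index}(\tau)\geq k}}\frac{V_\tau}{V_g}\leq C\Big(\frac{Cm^4k}{g}\Big)^k .
\]
\end{lem}

\begin{proof}
Let $N=2g-2$. Consider a type of index $j$, whose pieces have absolute Euler characteristics $\chi_1\geq\cdots\geq\chi_p$. We have $p\leq\min(m,j)+1$ and $N/\chi_1\leq p$, so \eqref{e:V2} gives
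\[
\frac{V_\tau}{V_g}\leq C^p\,\frac{\chi_1!\cdots\chi_p!}{N!}\leq C^p\binom Nj^{-1}.
\]
The $i$-th piece has at most $3\chi_i$ sides. For each $i\geq2$, write down these sides, followed by $\chi_i$ copies of a separator. This word has length at most $4j$ and determines $\tau$, which proves the first claim.

Types of index $j$ therefore contribute at most $C(Cm^4j/g)^j$. For $j\leq\sqrt N$, each of these bounds is at most half of the previous one.

If $j>\sqrt N$, we note that $N-j=\chi_1\geq N/(m+1)\geq\sqrt N$, so that $\binom Nj\geq2^{\sqrt N}$. There are at most $g^{Cm}$ types in all. These indices thus contribute at most $g^{Cm}2^{-\sqrt N}\leq g^{-k}$.
\end{proof}

Let $\mathrm{d}\rho(x)=\frac2x\sinh^2(x/2)\dd x$. By \eqref{e:mirz}, \eqref{e:V1} and the case $k=0$ of the lemma, for $f\geq0$ and $m\leq g^{1/20}$,
\begin{equation}\label{e:factorial}
\Eg\Big[\sum_{\#\fc=m}\ \prod_{\gamma\in\fc}f(\ell(\gamma))\Big]\leq\frac C{m!}\Big(\int f\dd\rho\Big)^m ,
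\end{equation}
where the sum runs over unordered and unoriented multi-curves. In particular $\Pg(\sys X\leq x)\leq Cx^2$.

\section{Rigidity of sums over closed geodesics}\label{s:rigid}

For a measurable function $G:\R_{>0}\to\R$, let $S_G(X)=\sum_{\gamma\in\cG(X)}G(\ell(\gamma))$. We show that a sum of this form which is never larger than the area is, with overwhelming probability, far smaller.

\begin{defa}
Let $D\geq1$. We call $G$ \emph{$D$-admissible} if:
\begin{enumerate}
\item[(i)] $|G(\ell)|\leq1+\log^+(1/\ell)$ for all $\ell$, and $G(\ell)=0$ for $\ell>D$;
\item[(ii)] $|S_G(X)|\leq g\,(1+\log^+(1/\sys X))$ for every $g\geq2$ and every $X\in\cM_g$.
\end{enumerate}
\end{defa}

\begin{thm}\label{t:moments}
There is an absolute constant $C_0$ such that, for any $D$-admissible $G$, any even $n\geq2$ and any $g\geq(nD)^{C_0}$,
\[
\Eg[S_G^n]\leq(nD)^{C_0n}.
\]
\end{thm}

\subsection{Asymptotic expansion of the moments}

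The following lemma is the analogue for moments of the expansion of a single trace in \cite{HMT}, and its proof follows the same lines.

\begin{lem}\label{l:expansion}
Assume that $G$ satisfies {\rm(i)}. Let $n\geq2$ and $k=\lceil4nD\rceil$. There is a polynomial $Q$ of degree $<k$ such that
\[
\big|\Eg[S_G^n]-Q(1/g)\big|\leq k^{Ck}g^{-k}\qquad\text{for all }g\geq k^C .
\]
\end{lem}

\begin{proof}
Let $\Lambda=nD$. We expand $S_G^n$ as a sum over $n$-tuples of geodesics of length at most $D$.

\emph{Step 1: the multi-curve of a tuple.} Consider a connected component of the union of the geodesics in a tuple. If it is not a simple closed geodesic, it fills a surface with geodesic boundary, whose interior is embedded and meets no other component. It cuts that surface into discs and annuli along the boundary. The area of each of these regions is at most the length of its frontier along the component. For an annulus, the length of its geodesic boundary satisfies the same bound. The filled surfaces therefore have total area at most $2\Lambda$, and so have at most $\Lambda$ boundary curves in all.

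Let $\fc$ be the multi-curve formed by these boundary curves and by the simple components. It has $m\leq2\Lambda$ components and total length at most $2\Lambda$. The filled surfaces are pieces of $\fc$ with $\chi\leq\Lambda$.

Grouping the tuples according to $\fc$, we write $S_G^n=\sum_\fc\Phi(\fc)$. The weight $\Phi(\fc)$ depends only on the lengths $\x$ of the curves, on the way their sides are distributed among the pieces, and on the geometry of the pieces with $\chi\leq\Lambda$. As $g\geq k^C$, the largest piece is not one of these.

\emph{Step 2: a crude bound on $\Phi$.} A geodesic in a tuple attached to $\fc$ is either a component of $\fc$, or lies inside a piece with $\chi\leq\Lambda$. By \eqref{e:count}, there are at most $C\Lambda^2e^D$ possibilities of the second kind. Such a geodesic crosses itself or another member of the tuple, so its length is at least $e^{-D}$ by the collar lemma. Hence
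\[
|\Phi(\fc)|\leq\Psi(\x):=\Big(C\Lambda^3e^D+2\sum_{i=1}^m\log^+(1/x_i)\Big)^n .
\]
Since $x(\log^+(1/x))^n\leq n^n$, we obtain
\begin{equation}\label{e:Psi}
\int_{|\x|\leq2\Lambda}\Psi(\x)\,e^{|\x|}\prod_ix_i\dd x_i\leq k^{Ck}.
\end{equation}

\emph{Step 3: integration.} We order and orient $\fc$, divide by $2^mm!$, and apply \eqref{e:mirz} to each type. By \eqref{e:V1}, \eqref{e:Psi} and Lemma \ref{l:types}, the types of index at least $k$ contribute at most $k^{Ck}g^{-k}$.

There are at most $k^{Ck}$ types of index $j<k$. They are described by the sides and genera of the pieces other than the largest, and this list does not depend on $g$. For such a type, the largest piece has signature $(g-a,b)$ with $2a-b=j$ and $b\leq2m\leq k$, so that $a\leq k$. Its boundary has length at most $4\Lambda\leq k$. After integrating out all other variables, the contribution of the type is
\[
\int_{|\x|\leq k}\frac{V_{g-a,b}(\x)}{V_g}\dd\nu(\x)
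\]
for a signed measure $\nu$ which is independent of $g$. By \eqref{e:V1}, \eqref{e:V2} and \eqref{e:Psi}, the total variation of $\nu$ is at most $k^{Ck}$. We conclude by Theorem \ref{t:HMT}.
\end{proof}

\subsection{Proof of Theorem \ref{t:moments}}

Let $k$ and $Q$ be as in Lemma \ref{l:expansion}. The polynomial $p(x)=x^nQ(x)$ has degree at most $d=2k$. Choose an integer $g_1\leq k^C$ such that $g_1\geq4d^2$, and such that the lemma holds with an error at most $1$ for all $g\geq g_1$.

The bound $\Pg(\sys X\leq x)\leq Cx^2$ and condition (ii) give $\Eg[S_G^n]\leq(Cng)^n$. Therefore
\[
|p(1/g)|\leq(Cn)^n\qquad\text{for all integers }g\geq g_1 .
\]
Let $\|\cdot\|$ be the supremum norm on $[0,1/g_1]$. By the Markov brothers' inequality, $\|q'\|\leq2d^2g_1\|q\|$ for any polynomial $q$ of degree at most $d$. Every point of the interval is within $g_1^{-2}$ of some $1/g$ with $g\geq g_1$. It follows that $\|p\|\leq(Cn)^n+\frac12\|p\|$, and then that
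\[
\|p^{(n)}\|\leq2(2d^2g_1)^n(Cn)^n .
\]
Now $p$ vanishes to order $n$ at $0$. Taylor's formula gives $\|Q\|\leq\|p^{(n)}\|/n!\leq k^{Cn}$. Thus $\Eg[S_G^n]\leq k^{Cn}+1$ for $g\geq g_1$, as claimed. \qed

\subsection{The contribution of the spectrum above $1/4$}

Let us set
\[
\lambda_*:=\frac14-\frac1{\log g}.
\]

\begin{prp}\label{p:bulk}
There is an absolute constant $c_1>0$ such that the following holds for large $g$. If $1\leq t\leq\log g\leq u\leq g^{c_1}$, then, with probability at least $1-2e^{-2u}$,
\[
\Tr e^{-\Delta}\leq I_1+u^C\qquad\text{and}\qquad\sum_{\lambda_j\geq\lambda_*}e^{-t\lambda_j}\geq I_t-u^Ce^{-t/4}.
\]
\end{prp}

\begin{proof}
\emph{Step 1: the test function.} Let $d=\lceil720(\log g)^3\rceil$. For $y\in[-1,2]$, let $P(y)$ be the probability that a binomial variable with parameters $d$ and $(y+1)/3$ is at most $d\big(\frac23+\frac1{12\log g}\big)$. This is a polynomial of degree at most $d$ with values in $[0,1]$. By Hoeffding's inequality, $P\geq1-g^{-10}$ on $[-1,1]$, and $P\leq g^{-10}$ on $[1+\frac1{2\log g},2]$.

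Set $\psi(r)=P(\cos r)$. Since $\cos(i\sigma)\geq1+\sigma^2/2$, we have
\[
\psi\in[0,1]\ \text{ for }\lambda\geq0,\qquad\psi\geq1-g^{-10}\ \text{ for }\lambda\geq\tfrac14,\qquad\psi\leq g^{-10}\ \text{ for }0\leq\lambda\leq\lambda_* .
\]
We take
\[
h(r)=e^{(t-1)\lambda_*}e^{-t\lambda}\psi(r),
\]
so that $0\leq h\leq e^{-\lambda}$ for all $\lambda\geq0$. In particular the corresponding function $F$ satisfies $|F|\leq1$.

Write $\psi=\sum_{|j|\leq d}a_je^{ijr}$, where $|a_j|\leq1$. Then $F(\ell)=e^{(t-1)\lambda_*}\sum_ja_jF_t(\ell-j)$. For $\ell\geq D:=2d+100\log g$, this gives
\[
|F(\ell)|\leq(2d+1)e^{-\ell^2/16t}\leq e^{-5\ell}.
\]

\emph{Step 2: admissibility.} The function $h$ is now fixed, and we apply \eqref{e:selberg} on a closed surface of arbitrary genus $g'$. By \eqref{e:count}, geodesics longer than $D$ contribute at most $Cg'e^{-4D}$. The spectral side is at most $\Tr e^{-\Delta}$, and $0\leq I(h)\leq Cg'$. By \eqref{e:b} and \eqref{e:apriori}, the function $C^{-1}G_F\mathbf 1_{(0,D]}$ is therefore $D$-admissible.

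\emph{Step 3: conclusion.} We apply Theorem \ref{t:moments} with $n=2\lceil u\rceil$. Here $nD\leq Cu^4$, so its hypothesis holds if $c_1$ is small. By Markov's inequality, with probability at least $1-e^{-2u}$,
\[
\Big|\sum_jh(r_j)-I(h)\Big|\leq u^C .
\]
We divide by $e^{(t-1)\lambda_*}\geq e^{t/4-2}$ and use the properties of $\psi$. There are at most $2g-2$ eigenvalues below $\lambda_*$, and $I_t\leq Cg$. We obtain
\[
\sum_{\lambda_j\geq\lambda_*}e^{-t\lambda_j}\geq I_t-e^2u^Ce^{-t/4}-Cg^{-9},
\]
which implies the second inequality. The first one follows from Steps 2 and 3 applied to $h=e^{-\lambda}$.
\end{proof}

\section{Short geodesics and tangles}\label{s:short}

\begin{nota}
From now on, $\eta\in(0,1/50]$ is fixed, and
\[
L=\eta\log g,\qquad t=\frac{\eta^2}{20}\log g,\qquad\log g\leq u\leq g^{c_0\eta},
\]
where $c_0=\min(c_1,1/30)$.
\end{nota}

\subsection{Saturated subsurfaces}

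\begin{defa}
A subsurface $Y\neq X$ is \emph{saturated} if:
\begin{enumerate}
\item[(a)] $Y^c$ contains no essential arc of length at most $L$ with endpoints on $\partial Y$;
\item[(b)] the primitive closed geodesics of length at most $L$ contained in $Y^c$ form a multi-curve.
\end{enumerate}
\end{defa}

By (a), the neighbourhood $N_{L/2}(Y)$ in $X$ is isometric to the corresponding neighbourhood in $Y^\infty$. A subsurface which is not saturated can be enlarged, by an argument familiar from \cite{MT}.

\begin{lem}\label{l:grow}
If $Y\neq X$ is not saturated, it is contained in a subsurface $Y'$ with $\chi(Y')=\chi(Y)+1$ and $\ell(\partial Y')\leq\ell(\partial Y)+6L$.
\end{lem}

\begin{proof}
In each case, we add to $Y$ a pair of pants of $Y^c$ with embedded interior.

If (a) fails, a shortest essential arc is simple. Together with the boundary curves it meets, it determines a pair of pants. Adding it increases the boundary length by at most $2L$.

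If $Y^c$ contains a non-simple primitive closed geodesic of length at most $L$, a shortest one is a figure-eight \cite[\S4.2]{Bus}. It fills a pair of pants of boundary length at most $2L$.

Otherwise, two simple closed geodesics $\alpha,\beta\subset Y^c$ of length at most $L$ cross. After cutting along $\alpha$, a sub-arc of $\beta$ is a simple essential arc. It determines a pair of pants of boundary length at most $6L$.
\end{proof}

\begin{lem}\label{l:rare}
For $g$ large and $1\leq j\leq g^{\eta/20}$, the probability that $X$ contains a subsurface $Y$ with $\chi(Y)=j$ and $\ell(\partial Y)\leq7Lj$ is at most $g^{-(1-8\eta)j}$.
\end{lem}

\begin{proof}
The subsurface is determined by its boundary, oriented so that $Y$ is on the left. This multi-curve has $m\leq3j$ components. Its largest piece has $\chi\geq(2g-2)/(m+1)>j$, and so lies outside $Y$. The index is thus at least $j$. By \eqref{e:mirz}, \eqref{e:V1} and Lemma \ref{l:types}, the expected number of such subsurfaces is at most
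\[
\sum_{m\leq3j}(7Lj)^{2m}e^{7Lj}\,C\Big(\frac{Cm^4j}g\Big)^j\leq\big(Cj^{11}L^6g^{7\eta-1}\big)^j\leq g^{-(1-8\eta)j}.\qedhere
\]
\end{proof}

\subsection{A Chernoff bound for multi-curves}

On average, simple closed geodesics contribute about $1$ to the heat trace, which is the contribution of the eigenvalue $\lambda_0=0$. The next proposition shows that they almost never contribute much more. The factor $2$ accounts for the two orientations.

\begin{prp}\label{p:chernoff}
For $g$ large, with probability at least $1-Ce^{-2u}$, every multi-curve $\fc$ whose components have length at most $L$ satisfies
\[
\sum_{\gamma\in\fc}2G_t(\ell(\gamma))\leq1+2u\,e^{-t/4}.
\]
\end{prp}

\begin{proof}
Let $W=2e^{t/4}G_t$. We first compute
\[
\int W\dd\rho=e^{t/4}\sum_{m\geq1}\int_0^\infty\frac{2\sinh^2(\ell/2)}{\sinh(m\ell/2)}F_t(m\ell)\dd\ell .
\]
For $m=1$, the integral is at most $\int_\R e^{\ell/2}F_t(\ell)\dd\ell=1$. For $m\geq2$, we have $\sinh(m\ell/2)\geq\frac m2\sinh\ell$. The fraction is then at most $2/m$, and the integral is at most $e^{-t/4}/m^2$. Hence $\int W\dd\rho\leq e^{t/4}+1$.

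By \eqref{e:b}, we have $W\leq Ct^{-1/2}(1+\log(1/\ell))$ for $\ell\leq1$, and $W\leq Ct^{-1/2}\ell e^{-\ell/2-\ell^2/4t}$ for $\ell\geq1$. For large $t$, this gives
\[
\int W^2e^W\dd\rho\leq C+\frac Ct\int_1^\infty\ell e^{-\ell^2/2t}\dd\ell\leq C .
\]
As $e^W-1\leq W+W^2e^W$, we deduce that $\int(e^W-1)\dd\rho\leq e^{t/4}+C$.

Let $M=\lceil g^{2\eta}\rceil$, which is at most $g^{1/20}$. We have $\rho([0,L])\leq e^L=g^\eta$. By \eqref{e:factorial}, the probability that some multi-curve has $M$ components of length at most $L$ is at most $Cg^{\eta M}/M!\leq Ce^{-M}\leq Ce^{-2u}$.

Outside this event, every $\fc$ as in the statement has fewer than $M$ components. Expanding the product,
\[
\exp\Big(\sum_{\gamma\in\fc}W(\ell(\gamma))\Big)=\sum_{\fc'\subset\fc}\prod_{\gamma\in\fc'}\big(e^{W(\ell(\gamma))}-1\big)\leq\Xi:=\sum_{\#\fc'<M}\ \prod_{\gamma\in\fc'}\big(e^{W(\ell(\gamma))}-1\big),
\]
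where the last sum runs over all multi-curves of $X$ with fewer than $M$ components. By \eqref{e:factorial}, $\Eg[\Xi]\leq C\exp(e^{t/4}+C)$. Markov's inequality shows that $\Xi\leq\exp(e^{t/4}+2u)$ with probability at least $1-Ce^{-2u}$.
\end{proof}

\section{The small spectrum is the spectrum of the tangles}\label{s:proof}

We say that $X$ is \emph{$u$-regular} if it satisfies the conclusions of Propositions \ref{p:bulk} and \ref{p:chernoff}. For large $g$,
\begin{equation}\label{e:regular}
\Pg(X\text{ is not $u$-regular})\leq\tfrac12e^{-u}.
\end{equation}
The two propositions of this section are deterministic statements about $u$-regular surfaces.

\subsection{The Dirichlet spectrum outside the tangles}

For a subsurface $Y\neq X$, let $\Delta^D$ be the Dirichlet Laplacian on $Y^c$, with eigenvalues $\lambda_0^D\leq\lambda_1^D\leq\cdots$. By the min-max principle, $\lambda_j^D\geq\lambda_j$ for all $j$.

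\begin{prp}\label{p:dirichlet}
Let $g$ be large and $X$ be $u$-regular. For any saturated subsurface $Y$ with $\chi(Y)+\ell(\partial Y)\leq u^3$,
\[
\lambda_1^D\geq\frac14-\frac{C\log u}{t}.
\]
\end{prp}

\begin{proof}
If $\lambda_1\geq\lambda_*$ there is nothing to prove, so we assume that $\lambda_1<\lambda_*$. We bound $\Tr e^{-t\Delta^D}$ from above and from below. Let $\theta=\min(1,\dist(\cdot,Y))$.

\emph{Step 1: the upper bound.} By the maximum principle, the Dirichlet heat kernel of $Y^c$ is at most the heat kernel of the complete surface obtained by attaching funnels to $Y^c$. We write the latter as a sum over the fundamental group and unfold as in the proof of \eqref{e:selberg}. All terms are positive, so
\[
\Tr e^{-t\Delta^D}\leq I_t+\sum_{\gamma\in\cG(X),\ \gamma\subset Y^c}G_t(\ell(\gamma)).
\]
For $\ell\geq L$, we have $G_t(\ell)\leq Ce^{-\ell^2/4t}\leq Ce^{-5\ell/\eta}$. By \eqref{e:count}, the geodesics longer than $L$ contribute at most $Cg^{\eta-4}\leq e^{-t/4}$. The others form a multi-curve, because $Y$ is saturated. By Proposition \ref{p:chernoff},
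\begin{equation}\label{e:upper}
\Tr e^{-t\Delta^D}\leq I_t+1+3u\,e^{-t/4}.
\end{equation}

\emph{Step 2: the cost of the Dirichlet condition at time one.} We claim that
\begin{equation}\label{e:A}
A:=\sum_{j\geq0}\big(e^{-\lambda_j}-e^{-\lambda_j^D}\big)\leq u^C .
\end{equation}
Let $(\varphi_j)$ be an orthonormal basis of real eigenfunctions of $X$. The function $\theta\varphi_j$ belongs to $H_0^1(Y^c)$. An integration by parts shows that its energy is $\lambda_j\|\theta\varphi_j\|^2+\int|\nabla\theta|^2\varphi_j^2$. By Jensen's inequality and the bound $e^{-x}\geq1-x$,
\[
\langle\theta\varphi_j,e^{-\Delta^D}\theta\varphi_j\rangle\geq e^{-\lambda_j}\int_X(\theta^2-|\nabla\theta|^2)\varphi_j^2 .
\]
The sum over $j$ of the left-hand sides is $\Tr(\theta e^{-\Delta^D}\theta)\leq\Tr e^{-\Delta^D}$. If $p_1$ denotes the heat kernel of $X$ at time $1$, we obtain
\[
A\leq\int_X(1-\theta^2+|\nabla\theta|^2)\,p_1(x,x)\dd x\leq2\int_{N_1(Y)}p_1(x,x)\dd x .
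\]
The function $p_1(x,x)-I_1/\area(X)$ is non-negative. Its integral over $X$ is $\Tr e^{-\Delta}-I_1$, which is at most $u^C$ by Proposition \ref{p:bulk}. Also, $\area N_1(Y)\leq Cu^3$ by \eqref{e:area}. This proves \eqref{e:A}.

\emph{Step 3: the lower bound.} If $\lambda_j\geq\lambda_*$, the mean value theorem gives
\[
e^{-t\lambda_j}-e^{-t\lambda_j^D}\leq t\,e^{-(t-1)\lambda_*}\big(e^{-\lambda_j}-e^{-\lambda_j^D}\big).
\]
By \eqref{e:A} and Proposition \ref{p:bulk}, and since $t\leq u$,
\[
\sum_{j:\,\lambda_j\geq\lambda_*}e^{-t\lambda_j^D}\geq I_t-u^Ce^{-t/4}.
\]
The indices $0$ and $1$ do not occur in this sum. Using $\theta$ as a test function, we find $\lambda_0^D\leq Cu^3/g$, and so $e^{-t\lambda_0^D}\geq1-g^{-1/2}\geq1-e^{-t/4}$. Altogether,
\begin{equation}\label{e:lower}
\Tr e^{-t\Delta^D}\geq I_t+1+e^{-t\lambda_1^D}-u^Ce^{-t/4}.
\end{equation}

Comparing \eqref{e:upper} and \eqref{e:lower} gives $e^{-t\lambda_1^D}\leq u^Ce^{-t/4}$, which is the claim.
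\end{proof}

\subsection{Comparison with the surface with funnels}

\begin{prp}\label{p:compare}
Under the hypotheses of Proposition \ref{p:dirichlet}, the estimate \eqref{e:main} holds for all $j\geq1$.
\end{prp}

\begin{proof}
Recall that $N_{L/2}(Y)$ can be seen both in $X$ and in $Y^\infty$.

For the lower bound, we apply Lemma \ref{l:IMS} in $X$ with $K=Y$ and $w=L/2$. It sends $H^1(X)$ into $H^1(Y^\infty)\oplus H_0^1(Y^c)$. This direct sum has at most $j$ eigenvalues below $\min(\mu_j(Y),\lambda_1^D)$, and no essential spectrum there. By the min-max principle,
\[
\lambda_j(X)\geq\min(\mu_j(Y),\lambda_1^D)-\pi^2/L^2 .
\]
We then use Proposition \ref{p:dirichlet} and the inequality $\mu_j(Y)\leq1/4$.

For the upper bound, we may assume that $\mu_j(Y)+\pi^2/L^2<1/4$. We apply Lemma \ref{l:IMS} in $Y^\infty$, with the same $K$ and $w$. The funnels have no Dirichlet spectrum below $1/4$. There is therefore a $j$-dimensional subspace of $H_0^1(N_{L/2}(Y))$ on which the Rayleigh quotient is at most $\mu_j(Y)+\pi^2/L^2$.

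We add to this subspace the function $\min(1,\dist(\cdot,N_{L/2}(Y)))$ on $X$. It vanishes on $N_{L/2}(Y)$, and its Rayleigh quotient is at most $Cu^3e^{L/2}/g\leq\pi^2/L^2$ by \eqref{e:area}. Hence $\lambda_j(X)\leq\mu_j(Y)+\pi^2/L^2$.
\end{proof}

\subsection{Proofs of Theorem \ref{t:structure} and Corollary \ref{c:free}}

We start from the empty subsurface and apply Lemma \ref{l:grow} for as long as the current subsurface is not saturated. After $j$ steps, we have a subsurface with $\chi=j$ and boundary length at most $6Lj$. By Lemma \ref{l:rare}, for $1\leq j\leq g^{\eta/20}$,
\begin{equation}\label{e:steps}
\Pg(\text{the process makes at least $j$ steps})\leq g^{-(1-8\eta)j}.
\end{equation}
Take $j=\lfloor u\rfloor+1$ and use \eqref{e:regular}. With probability at least $1-e^{-u}$, the surface $X$ is $u$-regular and the process stops at a saturated subsurface $Y$ with $\chi(Y)\leq u$. Then $\chi(Y)+\ell(\partial Y)\leq u^3$, and Proposition \ref{p:compare} proves Theorem \ref{t:structure}.

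For the corollary, let $u=g^{2c}$, where $c$ is so small that $2c\leq c_0\eta$ and the error in \eqref{e:main} is less than $\epsilon$. Assume that $X$ is $u$-regular and that $\lambda_k\leq1/4-\epsilon$, for some $k\leq g^c$. Then the process makes at least $k$ steps. Indeed, it would otherwise stop at a subsurface $Y$ with $\chi(Y)<k$, so that $\mu_k(Y)=1/4$ by Theorem \ref{t:BMM}, contradicting Proposition \ref{p:compare}.

For $k=1$, the first step produces a pair of pants or a once-holed torus of boundary length at most $6L$. This proves the first point. For the second, \eqref{e:regular} and \eqref{e:steps} give
\[
\Pg(\lambda_k\leq1/4-\epsilon)\leq g^{-(1-8\eta)k}+e^{-g^{2c}}\leq g^{-(1-9\eta)k}.\qed
\]

\section{The probability of having $k$ small eigenvalues}\label{s:sharp}

In this section, the integer $k\geq1$ is fixed.

\subsection{Surfaces with funnels and many small eigenvalues}

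The measure $\fm_k$ is infinite, and its density grows exponentially with the boundary length. The following lemma explains why the limit in Theorem \ref{t:sharp} is nevertheless finite.

\begin{lem}\label{l:compact}
Let $\lambda\in(0,1/4)$.
\begin{enumerate}
\item There is $B=B(k,\lambda)$ such that every $Y\in\cY_k$ with $\mu_k(Y)\leq\lambda$ satisfies $\ell(\partial Y)\leq B$.
\item We have $0<\fm_k\{\mu_k\leq\lambda\}<\infty$ and $\fm_k\{\mu_k=\lambda\}=0$.
\end{enumerate}
\end{lem}

\begin{proof}
We start with a general observation. Consider disjoint simple geodesic arcs in $Y$, orthogonal to the boundary and of length at most $a$. Cut $Y$ along them, and let $\chi'$ be the sum of the absolute Euler characteristics of those components which are neither discs nor annuli. We claim that
\begin{equation}\label{e:cut}
\mu_{\chi'+1}(Y)\geq\frac14-\frac{\pi^2}{4w^2},\qquad w=\arcsinh\Big(\frac1{\sinh a}\Big).
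\end{equation}

Extend the arcs to complete geodesics of $Y^\infty$, and let $K$ be their union. In the universal cover, the nearest-point projection onto the convex lift of $Y$ is $1$-Lipschitz, and maps each lift of an extended arc to the lift of the arc. By the collar lemma in the double of $Y$, distinct lifts are therefore at distance at least $2w$. So $N_w(K)$ is a disjoint union of domains of the hyperbolic plane, and has no Dirichlet spectrum below $1/4$.

Attaching half-planes to a component of $Y^\infty\setminus K$ gives a complete surface with the same topology. By Theorem \ref{t:BMM}, $Y^\infty\setminus K$ has at most $\chi'$ Dirichlet eigenvalues below $1/4$. Lemma \ref{l:IMS} now gives \eqref{e:cut}.

(1) Let $a$ be the length of a shortest essential arc of $Y$. The $a/2$-neighbourhood of $\partial Y$ is embedded, so $a\leq4\pi k/\ell(\partial Y)$ by comparing areas. Cutting along this arc creates no disc, so $\chi'=k-1$. If $\ell(\partial Y)$ is large, \eqref{e:cut} gives $\mu_k(Y)>\lambda$.

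(2) Finiteness follows from (1). For positivity, take $k$ disjoint pairs of pants with short boundaries. On each of them, the function $\max(0,1-\dist(\cdot,Y))$ has a small Rayleigh quotient, so $\mu_k\leq\lambda$ on an open set.

For the last assertion, it is enough to show that $\lambda$ is not an eigenvalue of $Y^\infty$ for almost every connected $Y$ of a given topology. Write $\lambda=s(1-s)$ with $s>1/2$. Then $\lambda$ is an eigenvalue if and only if the Selberg zeta function $Z_Y$ vanishes at $s$ \cite[Chapter 10]{Bor}. The number $Z_Y(s)$ is the Fredholm determinant of a transfer operator which depends analytically on the Schottky generators \cite[Chapter 15]{Bor}. It is thus a real-analytic function on the connected Teichm\"uller space with free boundary lengths.

This function is not identically zero. Indeed, we can build $Y$ by gluing right-angled hexagons along very short sides, and then $\mu_1(Y)>\lambda$ by \eqref{e:cut} with $\chi'=0$. Its zero set therefore has measure zero.
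\end{proof}

\subsection{Counting tangles of bounded size}

\begin{lem}\label{l:expect}
Let $\Phi$ be a bounded measurable function on $\cY_k$, vanishing when $\ell(\partial Y)>B$. Then
\[
\lim_{g\to\infty}g^k\,\Eg\Big[\sum_{Y\subset X,\ \chi(Y)=k}\Phi(Y)\Big]=\frac1{(8\pi^2)^k}\int\Phi\dd\fm_k .
\]
\end{lem}

\begin{proof}
A subsurface with $n$ boundary curves gives rise to $n!$ ordered multi-curves, oriented with $Y$ on their left. If $Y^c$ is disconnected, the index is at least $k+1$. By Lemma \ref{l:types} and \eqref{e:V1}, these types contribute $O(g^{-k-1})$.

If $Y^c$ is connected, it has signature $(h,n)$ with $2h-2+n=2g-2-k$. We apply \eqref{e:mirz} and \eqref{e:V3}. Each boundary curve carries the weight $x\cdot\frac{\sinh(x/2)}{x/2}=2\sinh(x/2)$, and we recognize \eqref{e:mk}.
\end{proof}

\subsection{Proof of Theorem \ref{t:sharp}}

Let us write
\[
\boldsymbol\lambda(X)=\big(\min(\lambda_j,\tfrac14)\big)_{1\leq j\leq k},\qquad\boldsymbol\mu(Y)=(\mu_j(Y))_{1\leq j\leq k}.
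\]
Let $f$ be a continuous function on $[0,1/4]^k$ which vanishes when the last coordinate is close to $1/4$. We shall prove that
\begin{equation}\label{e:vague}
\lim_{g\to\infty}g^k\,\Eg[f(\boldsymbol\lambda)]=\frac1{(8\pi^2)^k}\int f(\boldsymbol\mu)\dd\fm_k .
\end{equation}
Choose $\lambda'<1/4$ strictly larger than the last coordinate of every point in the support of $f$, and let $B=B(k,\lambda')$. Let $\cN$ be the number of subsurfaces $Y\subset X$ with $\chi(Y)=k$ and $\mu_k(Y)\leq\lambda'$. They all have boundary length at most $B$.

We take $\eta=\frac1{100(k+1)}$ and $u=(\log g)^2$, so that the error in \eqref{e:main} tends to zero. Let $\cE$ be the event that $X$ is $u$-regular and contains no subsurface with $\chi=k+1$ and boundary length at most $7L(k+1)$. By \eqref{e:regular} and Lemma \ref{l:rare},
\begin{equation}\label{e:Ec}
\Pg(\cE^c)\leq g^{-k-0.9}.
\end{equation}

\emph{Step 1: on $\cE$, we have $\cN\leq1$.} By Lemma \ref{l:grow}, any subsurface with $\chi=k$ and boundary length at most $B$ is saturated. Let $Y$ and $Y'$ be two of them. By Bers' theorem, $Y'$ has a pants decomposition with lengths bounded in terms of $k$ and $B$. For large $g$, each of these pairs of pants is thus filled by a figure-eight of length at most $L$.

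This geodesic does not cross $\partial Y$, by condition (a), and does not lie in $Y^c$, by condition (b). It therefore lies in $Y$, and so does the pair of pants it fills. Hence $Y'\subset Y$, and $Y'=Y$ because the areas are equal.

\emph{Step 2: comparison on $\cE$.} If $\cN=1$, Proposition \ref{p:compare} applies to the subsurface $Y$ in question. By uniform continuity, $f(\boldsymbol\lambda)=f(\boldsymbol\mu(Y))+o(1)$.

If $\cN=0$, we run the process of Lemma \ref{l:grow} from the empty subsurface. On $\cE$, it stops at a saturated subsurface $Y$ with $\chi(Y)\leq k$. We have $\mu_k(Y)>\lambda'$, by Theorem \ref{t:BMM} if $\chi(Y)<k$ and because $\cN=0$ otherwise. By Proposition \ref{p:compare}, $f(\boldsymbol\lambda)=0$ for large $g$.

In both cases, uniformly on $\cE$,
\begin{equation}\label{e:onE}
\Big|f(\boldsymbol\lambda)-\sum_{Y\subset X,\ \chi(Y)=k}f(\boldsymbol\mu(Y))\Big|\leq o(1)\,\cN .
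\end{equation}

\emph{Step 3: the complement of $\cE$.} Let $Z$ be the number of elements of $\cG(X)$ of length at most $B$. A subsurface is determined by its oriented boundary, so $\cN\leq(1+Z)^{3k}$. By \eqref{e:count}, a constant multiple of $\mathbf 1_{(0,B]}$ is admissible. Theorem \ref{t:moments} then shows that each moment of $Z$, and hence of $\cN$, is bounded as $g\to\infty$. By H\"older's inequality with a large exponent and \eqref{e:Ec},
\[
\Eg[(1+\cN)\mathbf 1_{\cE^c}]=o(g^{-k}).
\]

By Lemma \ref{l:expect}, we have $\Eg[\cN]=O(g^{-k})$. Taking expectations in \eqref{e:onE} and using that lemma once more proves \eqref{e:vague}.

\emph{Step 4: conclusion.} By Lemma \ref{l:compact}, the limit measure in \eqref{e:vague} gives finite positive mass to the set where the last coordinate is at most $\lambda$, and no mass to its boundary. We may therefore apply \eqref{e:vague} to the product of the indicator function of this set with any continuous function. This gives the asymptotics of $\Pg(\lambda_k\leq\lambda)$ and the conditional limit law.

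Finally, the same result for $k+1$ gives $\Pg(\lambda_{k+1}\leq1/4-\epsilon)=O(g^{-k-1})$ for every $\epsilon>0$. This is negligible compared to $\Pg(\lambda_k\leq\lambda)$, which proves the last assertion. \qed

\end{document}
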